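# Sets of divergence of power series and trigonometric series

Claude

*Autonomous unpublished manuscript*

**Abstract.** The set where a power series diverges on its circle of convergence is of type $G_{\delta\sigma}$. Every $G_\delta$ set arises in this way, but not every $G_{\delta\sigma}$ set does. In this paper we determine exactly which sets arise. A $G_{\delta\sigma}$ set $E$ is a set of divergence if and only if its complement is covered by an increasing sequence of closed sets $F_N$ such that $\int_{\mathbb T\setminus F_N}|x-y|^{-1}dy=\infty$ for almost every $x\in E$. The same condition describes the sets of divergence of arbitrary trigonometric series, and of Fourier series of functions in $L^1$ or $H^1$. For $L^p$ and $H^p$, $1<p\le\infty$, we show that the sets of divergence are precisely the $G_{\delta\sigma}$ sets of measure zero. This is the exact converse of the Carleson–Hunt theorem.

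**Contents**

1. Introduction
2. Preliminaries
3. Proof of Theorem 1.3
4. Proof of Theorems 1.5 and 1.6

Appendix A. Infinite covers adapted to the Carleson operator: Proof of Lemma 3.4

## 1. Introduction

A classical theorem of Herzog and Piranian [HP] asserts that

$$
\begin{array}{c}\text{every }G_\delta\text{ subset of the unit circle is exactly the set of points}\\ \text{of the circle at which some power series diverges.}\end{array}\tag{1.1}
$$

It was preceded by Lusin's everywhere divergent series with coefficients tending to zero [Lus] and by the work of Mazurkiewicz [Maz]. It leaves the problem of describing all the sets that can occur. The same problem is classical for trigonometric series and for Fourier series, see [U, Kö]. By the Cauchy criterion such a set is always of type $G_{\delta\sigma}$. The known results fall into two groups, according to whether sets of positive measure are allowed.

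In the first group, Zeller [Ze] extended Kolmogorov's everywhere divergent example by proving the analog of (1.1) for Fourier series of integrable functions. Two examples show that the Borel class cannot be the whole answer.

- Example 1. Some $F_\sigma$ sets are not sets of divergence (Lukašenko [Luk], Körner [Kö]). Indeed, a series which converges on a dense $G_\delta$ set has uniformly bounded partial sums on some arc. By Carleson's theorem it then converges almost everywhere on that arc.
- Example 2. The arc cannot be replaced by a closed set of positive measure. Marcinkiewicz [Mar] found a Fourier series which diverges boundedly almost everywhere.

In the second group one considers $f\in L^p$ with $p>1$, so that the set of divergence is null [C, H]. Kahane and Katznelson [KK] proved that every null set is *contained* in the set of divergence of a continuous function. Equality was obtained for special classes of null sets in [EHP, Bu]. All null $G_{\delta\sigma}$ sets are known to occur for better behaved limiting processes: differentiation (Zahorski [Za]), radial limits of bounded analytic functions (Kolesnikov [Ko]), and a class of summation methods (Karagulyan [Ka]). Those results do not apply to partial sums. To our knowledge, no necessary and sufficient condition was known in either group.

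The goal of this article is to give one in both. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The *set of divergence* of a trigonometric series $\sum_{k\in\mathbb Z}c_ke^{ikx}$ is the set of all $x\in\mathbb T$ at which the sums $\sum_{|k|\le n}c_ke^{ikx}$ have no finite limit. A power series is viewed on the unit circle as a trigonometric series. For a closed set $F\subset\mathbb T$ we put

$$
\mathcal I_F(x):=\int_{\mathbb T\setminus F}\frac{dy}{|x-y|}=\int_0^\infty |B(x,t)\setminus F|\,\frac{dt}{t^2},\qquad x\in\mathbb T.\tag{1.2}
$$

**Theorem 1.3.** *For a set $E\subset\mathbb T$ the following statements are equivalent:*

(a) *$E$ is the set of divergence of a trigonometric series with complex coefficients.*

(b) *$E$ is the set of divergence of a power series with radius of convergence $1$.*

(c) *$E$ is the set of divergence of the Fourier series of a real function in $L^1(\mathbb T)$.*

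(d) *$E$ is the set of divergence of the Taylor series of a function in $H^1$.*

(e) *$E$ is of type $G_{\delta\sigma}$, and there are closed sets $F_1\subset F_2\subset\cdots$ such that $\mathbb T\setminus E\subset\bigcup_N F_N$ and, for every $N$,*
$$\mathcal I_{F_N}(x)=\infty\quad\text{for a.e. }x\in E.$$

**Remark 1.4.** One always has $\mathcal I_F=\infty$ outside $F$, so the last condition only concerns $E\cap F_N$. If $E$ is a $G_\delta$ set, the $F_N$ may be taken disjoint from $E$, and we recover (1.1) and its analog for Fourier series. Example 1 reflects the fact that $\mathcal I_F<\infty$ in the interior of $F$.

For $p>1$ the answer is simpler.

**Theorem 1.5.** *Let $1<p\le\infty$. For a set $E\subset\mathbb T$ the following statements are equivalent:*

(a) *$E$ is a $G_{\delta\sigma}$ set of measure zero.*

(b) *$E$ is the set of divergence of the Fourier series of a function in $L^p(\mathbb T)$.*

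(c) *$E$ is the set of divergence of the Fourier series of a bounded real function.*

(d) *$E$ is the set of divergence of a power series whose partial sums are uniformly bounded on $\mathbb T$.*

As an application, we show that the obstruction in Theorem 1.3 is present even when the series converges only on a nowhere dense set, and we find a sharp threshold. Let $0<\varepsilon_k<1/2$ with $\sum_{k\ge1}\varepsilon_k<\infty$. Starting from $[0,1]$, remove at step $k$ from each remaining arc the concentric open arc of relative length $\varepsilon_k$. Let $K$ be the resulting Cantor set.

**Theorem 1.6.** *Every $F_{\sigma\delta}$ subset of $K$ is the set of convergence of a power series if and only if $\sum_k k\,\varepsilon_k=\infty$.*

Continuous functions are not covered by these results.

The plan of the proof comes from the work of Cao, Martell and Olivo [CMO] on elliptic measure. They characterize absolute continuity by the almost everywhere finiteness of square functions of bounded solutions. In one direction they exhaust the boundary by sets on which a quantitative theorem applies. In the other they continue indefinitely the finite good covers of [KKoPT, KKiPT, CHMT]. From a null set this produces a single bounded solution which oscillates by a fixed amount infinitely often above each point of the set.

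We follow both steps. The additional difficulty is that our series must converge at *every* point outside the prescribed set. The main new tool is Lemma 2.6, which replaces the characteristic function of a piece of the cover by a bounded function that dominates its own Carleson maximal function at every point. Other borrowed devices are credited where they appear. The historical attributions are quoted from memory, and the only deep result used in the proofs is the Carleson–Hunt theorem.

Section 2 contains the notation and the estimates for the Carleson operator. We prove Theorem 1.3 in Section 3, and Theorems 1.5 and 1.6 in Section 4. The construction for null sets is carried out in Appendix A.

## 2. Preliminaries

### 2.1. Notation and conventions

- We write $|x-y|$ for the distance in $\mathbb T$, $B(x,r)=\{y:|x-y|<r\}$, and $|X|$ for Lebesgue measure. Arcs have positive length.
- The letters $c,C$ denote positive constants. They are absolute unless we say otherwise.
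- $M$ is the Hardy–Littlewood maximal operator, and $S_nf=\sum_{|k|\le n}\widehat f(k)e^{ikx}$.
- $\mathbb A$ is the algebra of continuous functions with $\|f\|_{\mathbb A}:=\sum_k|\widehat f(k)|<\infty$. It contains all Lipschitz functions.
- For $0<r\le\pi$ let $\Lambda_r(x)=(1-|x|/r)_+$. Its Fourier coefficients are non-negative, so $\|\Lambda_r\|_{\mathbb A}=1$.
- For $a\in\mathbb T$ we set $\psi_{a,d}=(2\Lambda_{4d}-\Lambda_{2d})(\cdot-a)$ if $0<d\le1/2$, and $\psi_{a,d}\equiv1$ if $d>1/2$. Thus $\mathbf 1_{B(a,2d)}\le\psi_{a,d}\le\mathbf 1_{B(a,8d)}$ and $\|\psi_{a,d}\|_{\mathbb A}\le3$.

### 2.2. The Carleson operator

For $f\in\mathbb A$ define
$$P_nf(x):=\sum_{k\ge n}\widehat f(k)e^{ikx},\qquad \mathcal Cf:=\sup_{n\in\mathbb Z}|P_nf|.$$
The functions $P_nf$ are equicontinuous, so $\mathcal Cf$ is continuous. The operator $\mathcal C$ is sublinear, $|f|\le\mathcal Cf\le\|f\|_{\mathbb A}$, and $\mathcal C(e^{ik\cdot}f)=\mathcal Cf$ for $k\in\mathbb Z$.

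The Carleson–Hunt theorem [C, H] states that $\|\sup_n|S_nf|\|_p\le C_p\|f\|_p$ for $1<p<\infty$. Hence the Fourier series of every $f\in L^p$, $p>1$, converges almost everywhere. Applying the estimate to $P_0f$ and $f-P_0f$ gives
$$\|\mathcal Cf\|_2\le C\|f\|_2.\tag{2.1}$$

Suppose that $\int|f(y)||x-y|^{-1}dy<\infty$. Summing a geometric progression and using the Riemann–Lebesgue lemma, we obtain
$$P_nf(x)=\frac{e^{inx}}{2\pi}\int_{\mathbb T}\frac{e^{-iny}f(y)}{1-e^{i(x-y)}}\,dy.\tag{2.2}$$
In particular,
$$\mathcal Cf(x)\le\int_{\mathbb T}\frac{|f(y)|}{|x-y|}\,dy.\tag{2.3}$$

**Lemma 2.4.** *Let $f\in\mathbb A$ and let $\theta$ be Lipschitz.*

(a) *$\mathcal C(\theta f)\le\|\theta\|_{\mathbb A}\,\mathcal Cf$.*

(b) *For all $n$ and $x$,*
$$|P_n(\theta f)(x)-\theta(x)P_nf(x)|\le\int_{\mathbb T}\frac{|\theta(y)-\theta(x)|}{|x-y|}|f(y)|\,dy.$$

(c) *If $f=0$ on $B(a,2d)$ and $|x-a|\le d$, then $\mathcal Cf(x)\le\mathcal Cf(a)+C\,Mf(a)$.*

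(d) *If $|x-a|\le d$, then $\mathcal Cf(x)\le\mathcal C(\psi_{a,d}f)(x)+4\,\mathcal Cf(a)+C\|f\|_\infty$.*

(e) *If $f$ is constant on a closed arc $J\ne\mathbb T$, then $\max_J\mathcal Cf\le4\max_{\partial J}\mathcal Cf+C\|f\|_\infty$.*

*Proof.* For (a), expand $\theta$ in its Fourier series. For (b), apply (2.3) to $(\theta-\theta(x))f$.

Part (c) follows from (2.2). The factor $e^{inx}$ has modulus one, and for $|y-a|\ge2d$ the kernels $(1-e^{i(x-y)})^{-1}$ and $(1-e^{i(a-y)})^{-1}$ differ by at most $Cd|y-a|^{-2}$. For (d), apply (c) and then (a) to $(1-\psi_{a,d})f$.

In (e) we may subtract a constant and assume that $f=0$ on $J$. Given $x$ in the interior of $J$, let $a$ be a nearest endpoint and $d=|x-a|$. Then $\psi_{a,d}f$ is supported where $d\le|y-x|\le9d$. Now use (d) and (2.3). ∎

### 2.3. Two fixed point constructions

Let $r=2\pi/m$ with $m\ge100$ an integer. We call the multiples of $r$ *nodes*, and the closed arcs between consecutive nodes *cells*. Let $V_r$ be the space of continuous real functions which are affine on each cell, with the norm
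$$\|f\|_{V_r}^2=r\sum_{z\text{ node}}f(z)^2.$$
This norm is comparable to $\|f\|_2$, uniformly in $r$. For $f\in V_r$ define $\mathcal Tf\in V_r$ by
$$\mathcal Tf(z):=\max_{|x-z|\le r}\mathcal Cf(x)\quad\text{at each node }z.$$

**Lemma 2.5.** *One has $\mathcal Tf\le\mathcal Cf+C\,Mf$ on $\mathbb T$. Moreover, there is an absolute constant $A_0\ge1$ such that $\|\mathcal Tf-\mathcal Tg\|_{V_r}\le A_0\|f-g\|_{V_r}$ for all $f,g\in V_r$.*

*Proof.* Fix $a\in\mathbb T$. Then $\mathcal Tf(a)\le\max_{|x-a|\le2r}\mathcal Cf(x)$. Let $f_1=\sum f(z)\Lambda_r(\cdot-z)$, the sum being over the nodes with $|z-a|\le5r$. Since $f$ is affine on cells, $\|f_1\|_{\mathbb A}\le C\,Mf(a)$. The function $f-f_1$ vanishes on $B(a,4r)$, so Lemma 2.4(c) with $d=2r$ gives the first claim.

The second claim follows from the first, from $|\mathcal Tf-\mathcal Tg|\le\mathcal T(f-g)$, and from the $L^2$ bounds for $\mathcal C$ and $M$. ∎

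The next result is a truncated form of the iteration of Rubio de Francia [R]. The point is that the truncation does not destroy the pointwise bound.

**Lemma 2.6.** *There is an absolute constant $C_0\ge1$ such that, for every finite union of closed arcs $X$, there is a Lipschitz function $h$ with*
$$\mathbf 1_X\le h\le1,\qquad \mathcal Ch\le C_0\,h\ \text{ everywhere on }\mathbb T,\qquad \|h\|_1\le C|X|^{1/2}.$$

*Proof.* For small $r$ there is $g\in V_r$ with $\mathbf 1_X\le g\le1$ and $\|g\|_2^2\le2|X|$. Let $\lambda=2A_0$. By Lemma 2.5 and the contraction principle, there is $h\in V_r$ with
$$h(z)=\min\{1,\ g(z)+\lambda^{-1}\mathcal Th(z)\}\quad\text{at each node }z.$$
Then $g\le h\le1$ and $\|h\|_{V_r}\le\|g\|_{V_r}+\frac12\|h\|_{V_r}$. This gives the first and third properties.

Suppose that $x$ lies in a cell on which $h\not\equiv1$. Let $z$ be a node of that cell at which $h$ is smallest. Then $h(z)<1$, so
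$$\mathcal Ch(x)\le\mathcal Th(z)\le\lambda h(z)\le\lambda h(x).$$

The remaining cells form maximal arcs on which $h\equiv1$. If $h\equiv1$ on $\mathbb T$, then $\mathcal Ch\equiv1$. Otherwise the endpoints of these arcs belong to cells of the first kind, so $\mathcal Ch\le\lambda$ there. Lemma 2.4(e) now gives $\mathcal Ch\le4\lambda+C=(4\lambda+C)h$ on these arcs. ∎

The second construction is related to the correction theorems of Men'shov and Kislyakov [Ki].

**Lemma 2.7.** *Let $U$ be open and let $Y$ be compact, with $\int_U|x-y|^{-1}dy=\infty$ for all $x\in Y$. Given $\varepsilon>0$, there are a Lipschitz function $\phi$ and a compact set $Y'\subset Y$ with $|Y\setminus Y'|\le\varepsilon$ such that*
$$0\le\phi\le\varepsilon\mathbf 1_U,\qquad\mathcal C\phi\le1\ \text{ on }\mathbb T,\qquad\int_{\mathbb T}\frac{\phi(y)}{|x-y|}\,dy>1\ \text{ for }x\in Y'.$$

*Proof.* Let $\lambda\ge2A_0$ be large, depending only on $\varepsilon$. Let $g\in V_r$ equal $1$ at the nodes $z$ with $\overline{B(z,r)}\subset U$, and $0$ at the other nodes. Then $g\le\mathbf 1_U$, and $g=1$ where $\operatorname{dist}(\cdot,\mathbb T\setminus U)>2r$. Write $k_x(y)=(|x-y|+r)^{-1}$. By monotone convergence and the compactness of $Y$, we can fix $r$ so small that
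$$\int gk_x>20\lambda,\qquad x\in Y.\tag{2.8}$$

The contraction principle gives $u\in V_r$ with $u(z)=(g(z)-\lambda^{-1}\mathcal Tu(z))_+$ at each node. Therefore, on all of $\mathbb T$,
$$0\le u\le g,\qquad g-u\le\lambda^{-1}\mathcal Tu.$$
If a cell has a node $z$ with $u(z)>0$, then $\mathcal Cu\le\mathcal Tu(z)<\lambda$ on that cell. On the other cells $u\equiv0$. By Lemma 2.4(e), we conclude that $\mathcal Cu\le5\lambda$ everywhere.

Fix $x\in\mathbb T$ and $d>0$. By Lemmas 2.5 and 2.4(d),
$$\mathcal Tu\le\mathcal C(\psi_{x,d}u)+4\,\mathcal Cu(x)+C\quad\text{on }B(x,d).$$
The Cauchy–Schwarz inequality, (2.1), and $u^2\le g^2\le g$ then give
$$\int_{B(x,d)}g\,\mathcal Tu\le C\big(1+\mathcal Cu(x)\big)\int_{B(x,8d)}g.$$
Multiplying by $(d+r)^{-2}$ and integrating over $d>0$, we obtain
$$\int g\,(\mathcal Tu)\,k_x\le C\big(1+\mathcal Cu(x)\big)\int gk_x.$$

On each cell, $k_x$ varies by a factor of at most $2$, and $\int g^2\ge\frac23\int g$. Hence $\int g^2k_x\ge\frac13\int gk_x$, and
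$$\int uk_x\ge\int g\,u\,k_x\ge\Big(\frac13-\frac{C(1+\mathcal Cu(x))}{\lambda}\Big)\int gk_x.$$

Set $Y'=\{x\in Y:\mathcal Cu(x)\le\lambda^{1/2}\}$. By (2.1), $|Y\setminus Y'|\le C/\lambda$. For large $\lambda$, the last display and (2.8) give $\int uk_x>5\lambda$ on $Y'$. The function $\phi=u/(5\lambda)$ has the required properties. ∎

## 3. Proof of Theorem 1.3

Clearly (b) and (c) each imply (a). Also (d) implies (b): the radius of convergence is $1$ if $E\neq\emptyset$, and for $E=\emptyset$ one can use $\sum_{k\ge1}z^k/k^2$. It is therefore enough to prove
$$\text{(a)}\Longrightarrow\text{(e)}\qquad\text{and}\qquad\text{(e)}\Longrightarrow\text{(c) and (d)}.$$

### 3.1. Proof of (a) ⟹ (e)

Let $E$ be the set of divergence of $\sum c_ke^{ikx}$. Write $\alpha_0=c_0$ and, for $k\ge1$,
$$\alpha_k(x)=c_ke^{ikx}+c_{-k}e^{-ikx},\qquad\beta_k(x)=c_ke^{ikx}-c_{-k}e^{-ikx}.$$
Let $s_n=\sum_{k=0}^n\alpha_k$. The set
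$$E=\bigcup_j\bigcap_l\bigcup_{m,n\ge l}\{|s_m-s_n|>1/j\}$$
is of type $G_{\delta\sigma}$.

Suppose first that $\limsup_k(|c_k|^2+|c_{-k}|^2)>2\delta^2$ for some $\delta>0$. The closed sets
$$F_N=\{x:|\alpha_k(x)|\le\delta\text{ for all }k\ge N\}$$
increase and cover $\mathbb T\setminus E$. By the Riemann–Lebesgue lemma,
$$\int_{F_N}|\alpha_k|^2=(|c_k|^2+|c_{-k}|^2)(|F_N|+o(1)),$$
which forces $|F_N|=0$. Thus $\mathcal I_{F_N}\equiv\infty$, and (e) holds.

From now on assume that $c_k\to0$ as $|k|\to\infty$. Let $F_N=\{x:\sup_n|s_n(x)|\le N\}$. These sets are closed, increase, and cover $\mathbb T\setminus E$. Fix $N$ and write $F=F_N$. We must show that the series converges almost everywhere on $\{\mathcal I_F<\infty\}$.

**Step 1: reduction to points of uniform density.** For $0<\rho\le1$ consider the closed set
$$K_\rho:=\{x:|B(x,r)\setminus F|\le r/4\text{ for all }0<r\le\rho\}\subset F.$$
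If $\mathcal I_F(x)<\infty$, then $|B(x,r)\setminus F|=o(r)$. Choose $\rho=1/j$, $j\in\mathbb N$, such that $|B(x,2r)\setminus F|\le r/4$ for all $r\le\rho$.

Let $y\in B(x,t)\setminus K_\rho$. Then $|B(y,r)\setminus F|>r/4$ for some $r\le\rho$. Necessarily $r<t$, since otherwise $B(y,r)\subset B(x,2r)$. Hence $M\mathbf 1_{B(x,2t)\setminus F}(y)>1/8$, and the weak type inequality gives
$$|B(x,t)\setminus K_\rho|\le C|B(x,2t)\setminus F|,\qquad t>0.$$
By (1.2), $\mathcal I_{K_\rho}(x)<\infty$.

It therefore suffices to fix $K=K_\rho\neq\emptyset$ and to prove convergence almost everywhere on $\{\mathcal I_K<\infty\}\subset K$. In the rest of this subsection, constants may depend on $N$, $\rho$ and $\sup_k|c_k|$.

**Step 2: the conjugate series.** We claim that
$$\Big|\sum_{k=n}^m\beta_k(x)\Big|\le C,\qquad x\in K,\quad1\le n\le m\le2n.\tag{3.1}$$
We use a device from the theory of conjugate series of Kuttner, Marcinkiewicz and Zygmund, see [Zy, Chapter XIII].

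The claim is trivial if $n<1/\rho$. Otherwise the definition of $K$ provides $t\in[\frac1{2n},\frac1n]$ with $x\pm t\in F$. Since
$$s_m(x+t)-s_m(x-t)=2i\sum_{k=1}^m\beta_k(x)\sin kt,$$
the sums on the right are uniformly bounded. For $n\le k\le2n$ we have $kt\in[\frac12,2]$. On this range $1/\sin kt$ is bounded and has bounded variation, so summation by parts gives (3.1).

**Step 3: local Fourier coefficients.** Let $T$ be the distribution $\langle T,g\rangle=\sum_kc_k\int g(y)e^{iky}dy$. Let $\varphi$ be smooth and supported in an arc of length $r\le1$ at distance at most $8r$ from $K$. Assume that $|\varphi^{(l)}|\le r^{-l}$ for $l=0,1,2$. We claim that
$$|\langle T,\varphi\,e^{in\cdot}\rangle|\le Cr,\qquad n\in\mathbb Z.\tag{3.2}$$

Choose $x\in K$ within distance $8r$ of the arc, and regard $\varphi$ as a function on $\mathbb R$ supported in $[x-9r,x+9r]$. The function $\mu(\xi)=\int\varphi(x+t)e^{i(\xi+n)t}dt$ satisfies
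$$|\mu(\xi)|+r^{-1}|\mu'(\xi)|\le Cr\,(1+r|\xi+n|)^{-2}.$$
If $\mu_e$ and $\mu_o$ are its even and odd parts, then
$$e^{-inx}\langle T,\varphi\,e^{in\cdot}\rangle=\sum_{k\ge0}\alpha_k(x)\mu_e(k)+\sum_{k\ge1}\beta_k(x)\mu_o(k).$$

Summation by parts bounds the first sum by $N\|\mu'\|_{L^1(\mathbb R)}\le Cr$. Summation by parts on dyadic blocks, together with (3.1), bounds the second by
$$C\|\mu'\|_{L^1(\mathbb R)}+C\sum_{j\ge0}|\mu_o(2^j)|.$$
For $2^j\le1/r$ we have $|\mu_o(2^j)|\le Cr^22^j$. The points $\pm2^j$ with $2^j>1/r$ are $1/r$-separated, so the decay of $\mu$ shows that they contribute at most $Cr$. This proves (3.2).

**Step 4: conclusion.** Let $\chi_0=1$. For $j\ge1$ choose smooth functions $\chi_j$ with $|\chi_j^{(l)}|\le C2^{jl}$ for $l\le2$, such that $\chi_j=1$ where $\operatorname{dist}(\cdot,K)\le2^{-j}$ and $\chi_j=0$ where $\operatorname{dist}(\cdot,K)\ge2^{1-j}$. Put
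$$\eta_j=\chi_j-\chi_{j+1},\qquad W_j=\{y:2^{-j-2}\le\operatorname{dist}(y,K)\le2^{2-j}\}.$$
The sets $W_j$ lie in $\mathbb T\setminus K$ and have bounded overlap.

For $j\ge1$, take a standard smooth partition of unity subordinate to arcs of length $2^{-j-2}$, and apply (3.2) to each piece. The arcs that meet the support of $\eta_j$ lie in $W_j$. For smooth $g$ we obtain
$$|\langle T,\eta_jg\rangle|\le C\|g\|_{C^2}|W_j|,\qquad|\langle T,\chi_jg\rangle|\le C\|g\|_1+C2^{-j}\|g\|_{C^2}.$$
By the first estimate, $\chi_jT$ converges to a distribution $T_\infty$. By the second, $T_\infty$ is a bounded function. Thus, with $D_n(t)=(e^{-int}-e^{i(n+1)t})/(1-e^{it})$,
$$s_n(x)=S_nT_\infty(x)+\frac1{2\pi}\sum_{j\ge0}\langle T,\eta_jD_n(x-\cdot)\rangle.\tag{3.3}$$

Let $x\in K$. Each function $\eta_j/(1-e^{i(x-\cdot)})$ is smooth. Since $c_k\to0$, each term of the sum in (3.3) tends to $0$ as $n\to\infty$. Applying (3.2) to the pieces of this function also gives, uniformly in $n$,
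$$|\langle T,\eta_jD_n(x-\cdot)\rangle|\le C\int_{W_j}\frac{dy}{|x-y|},\qquad j\ge1.$$
If $\mathcal I_K(x)<\infty$, these bounds are summable, and hence $s_n(x)-S_nT_\infty(x)\to0$. Carleson's theorem applied to $T_\infty$ completes the proof. ∎

### 3.2. Proof of (e) ⟹ (c) and (d)

Null sets are handled by the following lemma, which is proved in Appendix A.

**Lemma 3.4.** *Let $Z\subset\mathbb T$ be a $G_{\delta\sigma}$ set of measure zero. There is $v\in H^\infty$ with $\sup_n\|S_nv\|_\infty\le1$ such that $S_nv(x)$ converges for every $x\notin Z$ and $\operatorname{Re}S_nv(x)$ diverges for every $x\in Z$.*

For sets of positive measure we need a version of the polynomials of Kolmogorov and Marcinkiewicz [Zy, Chapter VIII] that lives in the gaps of a given closed set.

**Lemma 3.5.** *Let $F$ be closed, let $Y$ be compact with $\mathcal I_F=\infty$ on $Y$, and let $\varepsilon>0$. There are a Lipschitz function $g$ and a compact set $Y'\subset Y$ with $|Y\setminus Y'|\le\varepsilon$ such that $g$ vanishes on $F$ and outside the $\varepsilon$-neighborhood of $Y$, and*
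$$\|g\|_1\le7\varepsilon,\qquad\mathcal Cg\le3\ \text{ on }F,\qquad\mathcal Cg\ge\tfrac1{30}\ \text{ on }Y'.$$

*Proof.* Apply Lemma 2.7 with $U=\{\operatorname{dist}(\cdot,Y)<\varepsilon\}\setminus F$ to obtain $\phi$ and $Y'$. For $a\in Y'$ choose $\rho_a>0$ with
$$\int\frac{\phi(y)}{|a-y|+\rho_a}\,dy=1,\qquad\text{and put}\qquad\theta_a(y):=\frac{1-e^{i(a-y)}}{|a-y|+\rho_a}.$$
The numerator and denominator of $\theta_a$ are $1$-Lipschitz, and $|\theta_a|\le1$. Hence
$$|\theta_a(y)-\theta_a(x)|\le\frac{2|x-y|}{|a-y|+\rho_a}.\tag{3.6}$$
By (2.2), $P_0(\theta_a\phi)(a)=1/(2\pi)>1/7$. By compactness there are $a_1,\dots,a_m\in Y'$ such that, writing $\theta_k=\theta_{a_k}$,
$$\max_k|P_0(\theta_k\phi)|>1/7\quad\text{on }Y'.\tag{3.7}$$

For a large even integer $L$ consider the Riesz product
$$g(y):=\phi(y)\prod_{k=1}^m\Big(1+\operatorname{Re}\big(\theta_k(y)e^{i3^kLy}\big)\Big)=\sum_{\sigma\in\{-1,0,1\}^m}u_\sigma(y)\,e^{iL\nu_\sigma y}.$$
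Here the integers $\nu_\sigma=\sum_k\sigma_k3^k$ are distinct. Also $u_\sigma=\Theta_\sigma\phi$, where $\Theta_\sigma$ is the product of the factors $\theta_k/2$ with $\sigma_k=1$ and $\overline{\theta_k}/2$ with $\sigma_k=-1$.

If $\Theta_\sigma$ has $s$ factors, then (3.6) and the choice of $\rho_a$ give
$$\int\frac{|\Theta_\sigma(y)-\Theta_\sigma(x)|}{|x-y|}\,\phi(y)\,dy\le s\,2^{1-s}\le1.$$
By Lemma 2.4(b), $\mathcal Cu_\sigma\le2$ everywhere.

Now let $L\to\infty$. The functions $u_\sigma\in\mathbb A$ do not depend on $L$, and the errors below are uniform in $x$ and $n$. Since $g\ge0$, we have $\|g\|_1=\int\phi+o(1)\le7\varepsilon$.

Given $n$, at most one $\sigma$ satisfies $|n-L\nu_\sigma|<L/2$. For every other $\sigma$, the function $P_n(u_\sigma e^{iL\nu_\sigma\cdot})$ is within $o(1)$ of either $0$ or $u_\sigma e^{iL\nu_\sigma\cdot}$. All the $u_\sigma$ vanish on $F$, so $\mathcal Cg\le2+o(1)$ on $F$.

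Finally,
$$P_{3^kL}\,g-P_{3^kL+L/2}\,g=\tfrac12e^{i3^kLx}P_0(\theta_k\phi)+o(1).$$
By (3.7), $2\,\mathcal Cg\ge\frac1{14}-o(1)$ on $Y'$. It remains to take $L$ large. ∎

Assume now that (e) holds, and write $F_\infty=\bigcup_NF_N$.

**Step 1: the blocks.** We construct an $F_\sigma$ set $E'\subset E$ with $|E\setminus E'|=0$, and Lipschitz functions $g_m$, $m\ge1$, with the following properties:

(i) $\sum_m\|g_m\|_1<\infty$.

(ii) If $x\in F_\infty$, then $g_m(x)=0$ for all large $m$.

(iii) If $x\notin E$, then $\mathcal Cg_m(x)\to0$.

(iv) If $x\in E'$ or $x\in E\setminus F_\infty$, then $\limsup_m\mathcal Cg_m(x)>0$.

The sequence $\{g_m\}$ will be an enumeration of two families.

For the first family, use (e) and inner regularity to find compact sets $Y_j\subset E$, $j\ge1$, such that $|E\setminus\bigcup_jY_j|=0$ and $\mathcal I_{F_N}=\infty$ on $Y_j$ for all $N,j$. For $j,l\ge1$ apply Lemma 3.5 to $F_{j+l}$, $Y_j$ and $\varepsilon=2^{-l}$. Let $Y'_{j,l}$ be the resulting set, and let $g_{j,l}$ be $2^{-j}$ times the resulting function. Put
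$$E'=\bigcup_{j,l}\bigcap_{l'\ge l}Y'_{j,l'}.$$
Then $|E\setminus E'|=0$, the family satisfies (i) and (ii), and (iv) holds on $E'$.

To check (iii), let $x\notin E$ and choose $N$ with $x\in F_N$. For $j\ge N$ we have $\mathcal Cg_{j,l}(x)\le3\cdot2^{-j}$. For each fixed $j$ we have $x\notin Y_j$, so $\mathcal Cg_{j,l}(x)\to0$ as $l\to\infty$ by (2.3).

The second family follows the idea of [HP] and deals with the null set $Z_0=E\setminus(E'\cup F_\infty)$. Choose open sets $U_N\supset Z_0$ with $U_N\cap F_N=\emptyset$ and $|U_N|\le2^{-N}$. List the closed Whitney arcs of all the $U_N$ in one sequence. Cut the $j$-th arc, which comes from some $U_N$, into finitely many equal closed arcs $J$ with
$$|J|\le\frac1{4j}\operatorname{dist}(J,\mathbb T\setminus U_N).$$
To each $J$ associate a Lipschitz function $b_J$ with $\mathbf 1_J\le b_J\le\mathbf 1_{3J}$, where $3J$ is the concentric arc three times as long. For fixed $N$, the arcs $3J$ form a locally finite family in $U_N$.

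Property (i) is clear. Each $x\in Z_0$ lies in some $J$ for every $N$, and there $\mathcal Cb_J(x)\ge b_J(x)=1$. This gives (iv) on $Z_0$.

Let $x\in F_\infty$. Then $x\in U_N$ for only finitely many $N$, and (ii) follows from local finiteness. If $x\notin U_N$, then (2.3) gives $\mathcal Cb_J(x)\le C/j$. If $x\in U_N$, then all but finitely many of the arcs $3J$ from $U_N$ stay at a fixed positive distance from $x$, while $\|b_J\|_1\to0$. Hence (iii) holds as well.

**Step 2: placing the blocks.** The set $Z=E\setminus E'$ is a null $G_{\delta\sigma}$. Let $v$ be the function given by Lemma 3.4.

Approximate $g_m$ within $2^{-m}$ in $\mathbb A$ by a trigonometric polynomial. Multiply it by a character to obtain a polynomial $Q_m$ with spectrum in some interval $[0,L_m)$, where $L_m\in\mathbb N$. Set
$$R_m:=Q_m\,(1+e^{iL_mx}+ie^{2iL_mx}).$$
Since $\widehat v(k)\to0$, we can choose integers $n_m\ge1$ with $n_{m+1}>n_m+3L_m$ such that the windows $\Delta_m=[n_m,n_m+3L_m)$ satisfy
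$$\sum_{k\in\Delta_m}|\widehat v(k)|\le2^{-m}.\tag{3.8}$$
By (i),
$$f:=v+\sum_me^{in_mx}R_m\in H^1.$$
We show that $S_nf(x)$ converges for $x\notin E$, and that $\operatorname{Re}S_nf(x)$ diverges for $x\in E$. Then $f$ proves (d) and $\operatorname{Re}f$ proves (c).

*Case 1: $x\notin E$.* Here $x\in F_\infty$, so $\sum_m|R_m(x)|<\infty$ by (ii). By (iii), $\mathcal CR_m(x)\to0$. Since $S_nv(x)$ converges, so does $S_nf(x)$.

*Case 2: $x\in E'$ or $x\in E\setminus F_\infty$.* By (iv), there is $\delta>0$ such that for infinitely many $m$ some number $\zeta=e^{in_mx}P_nQ_m(x)$ has $|\zeta|\ge\delta$. Put $\omega=e^{iL_mx}$. Each of $\zeta$, $\omega\zeta$ and $i\omega^2\zeta$ is a sum of consecutive terms of $e^{in_mx}R_m(x)$.

These three numbers cannot all be purely imaginary: if the first two are, then $\omega=\pm1$ and the third is real and nonzero. By compactness, one of them has real part of modulus at least $c\delta$. In view of (3.8), the sequence $\operatorname{Re}S_nf(x)$ is not Cauchy.

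*Case 3: $x\in Z\cap F_\infty$.* The sequence $\operatorname{Re}S_nv(x)$ diverges. By (3.8), it still diverges when $n$ is restricted to the complement of $\bigcup_m\Delta_m$. For such $n$, the number $S_n(f-v)(x)$ is a partial sum of $\sum_me^{in_mx}R_m(x)$, and this series converges by (ii). Hence $\operatorname{Re}S_nf(x)$ diverges.

These cases cover $\mathbb T$, and Theorem 1.3 is proved. ∎

## 4. Proof of Theorems 1.5 and 1.6

*Proof of Theorem 1.5.* Lemma 3.4 shows that (a) implies (c) and (d). A power series with uniformly bounded partial sums is the Fourier series of a bounded function, so (c) and (d) each imply (b). Finally, (b) implies (a) by the Carleson–Hunt theorem, since every set of divergence is of type $G_{\delta\sigma}$. ∎

*Proof of Theorem 1.6.* Constants here may depend on $\{\varepsilon_k\}$. The arcs that remain after step $k$ have length between $c2^{-k}$ and $2^{-k}$. The proportion of each that is removed later is
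$$1-\prod_{j>k}(1-\varepsilon_j)\ge c\sum_{j>k}\varepsilon_j.$$
By (1.2), for every $x\in K$,
$$\mathcal I_K(x)\ge c\sum_{k\ge0}\sum_{j>k}\varepsilon_j=c\sum_jj\,\varepsilon_j.$$
If this sum is infinite, then $\mathcal I_K\equiv\infty$. Condition (e) of Theorem 1.3 then holds, with $F_N=K$, for the complement of any $F_{\sigma\delta}$ subset of $K$.

Suppose that the sum is finite. Summing over the arcs $I$ complementary to $K$, we get
$$\int_K\mathcal I_K\le C\sum_I|I|\log\frac{20}{|I|}\le C+C\sum_k\varepsilon_k\Big(k+\log\frac1{\varepsilon_k}\Big)<\infty.$$
Let $G\subset K$ be a null $G_\delta$ set which is dense in $K$, and let $F_N$ be closed sets covering $G$. By Baire's theorem, some $F_N$ contains a nonempty set $K\cap J$ with $J$ an open arc. Then $\mathcal I_{F_N}<\infty$ almost everywhere on $K\cap J$. This set has positive measure, and almost all of it lies outside $G$. Thus (e) fails for $\mathbb T\setminus G$, and $G$ is not a set of convergence. ∎

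## Appendix A. Infinite covers adapted to the Carleson operator: Proof of Lemma 3.4

In [CMO] a null set is placed inside an infinite nested sequence of sets, and the solution alternates between two values from one layer to the next. Here the layers are the level sets $\{w>\pi\ell\}$, $\ell\ge1$, of a function $w$ built from the majorants of Lemma 2.6. The partial sums will follow $e^{iw}$ as $w$ is built up. We begin with a single step of the construction.

**Lemma A.1.** *Given a Lipschitz function $b$, an integer $d\ge0$ and $\varepsilon>0$, there is $\delta>0$ with the following property. Let $X$ be a finite union of closed arcs with $|X|\le\delta$, let $h$ be given by Lemma 2.6, and put $H=P_0h+P_1h$. Then*
$$\operatorname{Re}H=h,\qquad|H|\le2C_0h,$$
*and there is a trigonometric polynomial $Q$ with spectrum in $(d,\infty)$ such that*
$$|Q-bH|\le\varepsilon,\qquad\mathcal CQ\le2C_0|b|\,h+\varepsilon.$$

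*Proof.* Since $h$ is real, $\operatorname{Re}H=h$. We have $P_nH=2P_nh$ for $n\ge1$, and $P_nH=H$ for $n\le0$. Therefore
$$|H|\le\mathcal CH\le2\,\mathcal Ch\le2C_0h,\qquad\|H\|_1\le C\delta^{1/2}.$$
By Lemma 2.4(b),
$$|P_n(bH)-b\,P_nH|\le C\operatorname{Lip}(b)\,\delta^{1/2}\quad\text{for all }n.$$
For small $\delta$, the function $P_0(bH)$ thus satisfies both required estimates with $\varepsilon/3$ in place of $\varepsilon$.

Discarding its frequencies $0,\dots,d$ changes it by at most $C(d+1)\|b\|_\infty\delta^{1/2}\le\varepsilon/3$ in $\mathbb A$, if $\delta$ is small. Discarding a sufficiently distant tail changes it by at most $\varepsilon/3$ more, and gives $Q$. ∎

**Lemma A.2.** *Let $G$ be a $G_\delta$ set of measure zero. There are two power series with partial sums bounded by $2$ on $\mathbb T$ such that:*

(a) *At each point, each of the two series either converges, or the real parts of its partial sums satisfy $\limsup-\liminf\ge1$.*

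(b) *The union of their sets of divergence is $G$.*

*Proof.* Write $G=\bigcap_{k\ge1}O_k$ with $O_k$ open, decreasing and different from $\mathbb T$. The Lipschitz functions
$$\tau_m:=\sum_{k=1}^m\min\{1,\ m\operatorname{dist}(\cdot,\mathbb T\setminus O_k)\},\qquad m\ge0,$$
increase with $m$. They tend to infinity on $G$ and stay bounded at each point outside $G$.

**Step 1: the recursion.** Put $\kappa=1/(4C_0^2)$ and $\varepsilon_m=2^{-m-4}$. We define analytic polynomials $f_m$ and Lipschitz functions $0\le w_m\le\tau_m$, starting from $f_0=1$ and $w_0=0$.

Given $f_m$ and $w_m$, choose an integer $d_m\ge\max\{m,\deg f_m\}$ and set
$$\gamma_m:=\min\{1,\ \tau_m-w_m\},\qquad b_m:=\kappa\gamma_m\,(e^{iw_m}-f_m).$$
Let $\delta_m$ be given by Lemma A.1 for $b_m,d_m,\varepsilon_m$. Let $X_m$ be any finite union of closed arcs with $|X_m|\le\delta_m$; it will be specified in Step 3. With $h_m,H_m,Q_m$ from that lemma, define
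$$s_m:=\kappa\gamma_mh_m,\qquad f_{m+1}:=f_m+Q_m,\qquad w_{m+1}:=w_m+s_m/16.$$
Then $w_{m+1}\le w_m+\gamma_m\le\tau_{m+1}$, so the recursion can be continued. The $Q_m$ have consecutive disjoint spectra, and the $f_m$ are partial sums of a single power series.

**Step 2: behavior at a point.** Let $t_m=\kappa\gamma_mH_m$. Then $\operatorname{Re}t_m=s_m\in[0,\kappa]$ and $|t_m|\le2C_0s_m$. Hence
$$|1-t_m|^2\le1-2s_m+4C_0^2s_m^2\le1-s_m,$$
so that $|1-t_m|\le1-s_m/2$. We also have
$$f_{m+1}-e^{iw_m}=(1-t_m)(f_m-e^{iw_m})+(Q_m-b_mH_m).$$
Therefore $e_m:=|f_m-e^{iw_m}|$ satisfies
$$e_{m+1}\le(1-s_m/2)\,e_m+s_m/16+\varepsilon_m.$$
By induction, $e_m\le\frac18+\sum_{j<m}\varepsilon_j$. Together with Lemma A.1, this gives
$$|f_m-e^{iw_m}|\le\tfrac14,\qquad\mathcal CQ_m\le\tfrac12C_0s_m+\varepsilon_m\le\tfrac14.\tag{A.3}$$
In particular, all partial sums of the series are bounded by $2$.

Let $w=\lim_mw_m=\frac1{16}\sum_ms_m$.

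- If $w(x)<\infty$, then $\sum_m\mathcal CQ_m(x)<\infty$ by (A.3), and the series converges at $x$.
- If $w(x)=\infty$, then $w_m(x)$ tends to infinity by steps of size at most $1/64$. By (A.3), the upper and lower limits of $\operatorname{Re}f_m(x)$ differ by at least $2\cos\frac1{64}-\frac12>1$.

This proves (a).

Since $w_m\le\tau_m$, we have $w<\infty$ outside $G$. On the other hand, $w(x)=\infty$ if $x\in G$ belongs to infinitely many $X_m$. Indeed, if $w(x)$ were finite, then $\gamma_m(x)=1$ for all large $m$. This would give $s_m(x)=\kappa$ infinitely often, a contradiction.

**Step 3: choice of the covers.** A single sequence $\{X_m\}$ may shrink too fast to cover $G$. We therefore run the recursion twice, in alternation. This is the splitting of a null set into two small sets due to Bartoszyński [Ba].

Since $|G|=0$, there are closed arcs $I_1,I_2,\dots$ with $\sum_k|I_k|<\infty$ such that each point of $G$ belongs to infinitely many of them. We choose integers $k_0<k_1<\cdots$ and set
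$$\widetilde X_j:=\bigcup_{k_j\le k<k_{j+1}}I_k.$$
The first run uses $X_m=\widetilde X_{2m}$, and the second uses $X_m=\widetilde X_{2m+1}$.

Suppose that $k_0,\dots,k_{j-1}$ have been chosen. Then $\widetilde X_0,\dots,\widetilde X_{j-2}$ are known. So the threshold $\delta$ for the step that will use $\widetilde X_j$ is already determined. Choose $k_j$, larger than the previous integers, with $\sum_{k\ge k_j}|I_k|\le\delta$. Then $|\widetilde X_j|\le\delta$ whatever the later choice of $k_{j+1}$, and both runs are well defined.

Each point of $G$ lies in infinitely many $\widetilde X_j$, hence in infinitely many with $j$ of a fixed parity. By Step 2, the corresponding series diverges there. Both series converge outside $G$, which proves (b). ∎

*Proof of Lemma 3.4.* We finish as in [Za]. Write $Z$ as a countable union of null $G_\delta$ sets and apply Lemma A.2 to each. This gives a sequence of power series with partial sums bounded by $2$. They are the Taylor series of functions $v_1,v_2,\dots\in H^\infty$. Each satisfies the alternative in Lemma A.2(a), and the union of their sets of divergence is $Z$. Let
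$$v:=\sum_{j\ge1}10^{-j}v_j.$$
Then $|S_nv|\le1$, and the series $S_nv=\sum_j10^{-j}S_nv_j$ converges uniformly in $n$. Hence $S_nv(x)$ converges for $x\notin Z$.

If $x\in Z$, let $j$ be the first index for which $S_nv_j(x)$ diverges. The upper and lower limits of $\operatorname{Re}S_nv(x)$ then differ by at least
$$10^{-j}-4\sum_{l>j}10^{-l}>0.$$
This completes the proof. ∎
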